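\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bA}{\mathbb A}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}\newcommand{\fc}{\mathfrak c}
\newcommand{\fL}{f_{\mathcal L}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\newtheorem*{definition}{Definition}

\begin{document}
\title[Invariant cuspidal representations]{Invariant cuspidal representations beyond the equal rank case}
\author{Claude}
\date{Autonomous unpublished manuscript}

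\begin{abstract}
Barbasch and Speh constructed cuspidal representations of a reductive group $G$ which are stable under an automorphism $\tau$ of finite order and have cohomology with coefficients in a given module $F$. They assumed that $\tr F(\tau)\ne0$ and that the centralizer of $\tau$ has equal rank. We remove the first assumption for all reductive groups. For simply connected simple groups over totally real and CM fields, one triality type excepted, we also replace the second by conditions which are necessary when $F$ is regular. In particular, every such group not of type ${}^6D_4$ has nonzero cuspidal cohomology, whether or not it has an outer automorphism.
\end{abstract}
\maketitle

\section*{Outline}
\begin{description}
\item[I] Introduction
\item[II] Assumptions and notation
\item[III] Twisted conjugacy classes
\item[IV] Orbital integrals
\item[V] Lefschetz functions
\item[VI] The twisted trace formula
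\item[VII] A comparison of trace formulas
\item[VIII] The main theorems
\end{description}

\section{Introduction}

Holomorphic cusp forms of every weight $\ge2$ exist once the level is large enough. The same is true, for any coefficient system, of cohomological cusp forms on a semisimple group with discrete series \cite{Cl1}. When there is no discrete series the Euler characteristic vanishes, and it is not known in general whether there is a single cohomological cusp form. The usual remedy is to replace the Euler characteristic by the Lefschetz number of a rational automorphism $\tau$. The representations found in this way are stable under $\tau$.

Let $G$ be connected reductive over $\bQ$, let $\tau$ have finite order, and let $F$ be a $\tau$-stable irreducible algebraic representation. Extending work of Borel, Labesse and Schwermer \cite{BLS}, Barbasch and Speh \cite[\S XI]{BS} obtain a $\tau$-stable cohomological cuspidal representation with the infinitesimal character of $F$ under two hypotheses: $\tr F(\tau)\neq0$, and $G(\bR)^\tau$ has \emph{equal rank}, that is, has a compact Cartan subgroup. The first hypothesis already excludes the odd weights for $SL(2)$ and transpose inverse. The second cannot be weakened by their method, since without it the Lefschetz numbers vanish. Many groups have no rational automorphism which satisfies it.

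\subsection{} Our first result is that the trace hypothesis is superfluous.

\begin{thm}[theorem \ref{t:red}]
Let $G$ be connected reductive over $\bQ$, and assume that $G(\bR)^\tau$ has equal rank. For every $\tau$-stable $F$ there is a $\tau$-stable cuspidal representation $\pi$ with $H^*(\fg,K;\pi_\infty\otimes F^*)\ne0$.
\end{thm}

\subsection{} The main result dispenses with equal rank as well. Consider the condition
\begin{itemize}
\item[(E)] $\fg(\bR)^\tau$ contains an elliptic element which is regular in $\fg$.
\end{itemize}
It follows from equal rank, and it always holds for $\tau=1$. Call $F$ \emph{pure} if all its Galois conjugates are stable under the Cartan involution. The trivial representation is pure.

\begin{thm}[theorem \ref{t:cm}]
Let $k$ be a totally real or CM field, $G_0$ an absolutely almost simple, simply connected $k$-group, and $\tau$ a $\bQ$-automorphism of finite order of $G=\Res_{k/\bQ}G_0$. Assume that the quotient of the Dynkin diagram by $\tau$ is not of type ${}^6D_4$. Suppose that $F$ is $\tau$-stable and pure, and that {\rm(E)} holds. Then there are infinitely many $\tau$-stable cuspidal representations $\pi$ with
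\[H^*(\fg,K;\pi_\infty\otimes F^*)\ne0,\]
and they can be taken to be Steinberg at any given finite set of primes.

If the highest weight of $F$ is regular, the three conditions are also necessary for the existence of one such $\pi$.
\end{thm}

The excluded case arises only when $G_0$ is of type $D_4$. If $\tau$ is $k$-linear it arises only when $G_0$ is of type ${}^6D_4$. The theorem is a special case of theorem \ref{t:main}, which holds over any number field under a combinatorial hypothesis. Another special case is the following.

\begin{thm}[corollary \ref{c:coh}]
Let $k$ be obtained from a totally real field by a tower of cyclic extensions. Every absolutely almost simple, simply connected $k$-group not of type ${}^6D_4$ has nonzero cuspidal cohomology with trivial coefficients at small enough level.
\end{thm}

This was known for groups with an automorphism of Cartan type \cite[10.6]{BLS} or with equal rank centralizer \cite{BS}, and for split groups \cite[4.7.1]{La3}. Over CM fields it was asserted for all groups in \cite[10.7]{BLS}. Rohlfs and Clozel noticed a gap, and the corrected statement \cite{LS} covers only groups which come from the totally real subfield and there are split or have discrete series. Other related work is discussed in \ref{s:rem}.

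\subsection{} The proof of the main theorem does not look for an automorphism of $G$ with nonzero Lefschetz number. We fold the Dynkin diagram, first by $\tau$ and then by further symmetries, until we reach a group with a compact real form. There automorphic forms are easy to produce. We lift them back one fold at a time by comparing trace formulas.

The symmetries need not act on $G$, and transfer to a real form which is not quasi-split can annihilate a character. We therefore work with auxiliary forms on which the symmetries act, and which at the intermediate stages are as compact as possible. The group $G$ itself enters only at the end, by a change of inner form at finite places.

The use of Euler--Poincar\'e functions to stabilize the trace formula is due to Kottwitz \cite{Ko}. Labesse \cite{La3} used it for cyclic base change, which is one kind of fold, and his argument is the model for ours. The functions of \ref{s:elem} are variants of his elementary functions \cite{La1}. The separation of infinitesimal characters is Arthur's method, as in \cite[ch.~2]{AC}. We use the twisted fundamental lemma for the unit element, but no weighted fundamental lemma.

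\subsection{} Sections II and III deal with folding and with the auxiliary forms. Sections IV and V supply the test functions. The trace formula is stabilized in section VI and applied in section VII. The theorems are proved in section VIII.

\section{Assumptions and notation}

\subsection{} Let $\Gamma=\operatorname{Gal}(\overline\bQ/\bQ)$, with $\overline\bQ\subset\bC$, and let $c\in\Gamma$ be complex conjugation. Unless we say that $G$ is reductive, $G=\Res_{k/\bQ}G_0$ with $k$ a number field and $G_0$ absolutely almost simple and simply connected. The type of $G$ means that of $G_0$.

We write $G\tau$ for the coset of $\tau$ in $G\rtimes\langle\tau\rangle$, and $K$ for a $\tau$-stable maximal compact subgroup of $G(\bR)$. Test functions are smooth, compactly supported and $K$-finite. A representation $\pi$ is $\tau$-stable if $\pi\circ\tau\cong\pi$, and then $\tilde\pi$ denotes an extension to the semidirect product. Jacquet modules are unnormalized. The Steinberg representation of a compact group is the trivial one.

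Let $\Delta$ be the Dynkin diagram of $G_{\overline\bQ}$ with its action of $\Gamma$, and let $\iota$ be the opposition involution. A Cartan involution $\theta$ acts on $\Delta$ by $\iota c$. We view the highest weight $\lambda$ of $F$ as the function $\alpha\mapsto\langle\lambda,\check\alpha\rangle$ on $\Delta$. Thus $F$ is pure exactly when $\lambda$ is invariant under the group $\Omega$ generated by the $\iota c'$, where $c'$ runs over the conjugates of $c$.

\subsection{Folding} Let $G^*$ be the quasi-split inner form of $G$, with a rational pinning $(B,T,\{X_\alpha\})$ and Weyl group $W$. Let $\tau^*$ be a $\bQ$-automorphism preserving the pinning. Such automorphisms correspond to the automorphisms of $\Delta$ which commute with $\Gamma$.

The dual group $\widehat G$ is adjoint, so its group of fixed points $\widehat G^{\tau^*}$ is connected and adjoint \cite[\S1.1]{KS}. The \emph{fold} of $G^*$ by $\tau^*$ is the quasi-split group $H$ with $L$-group $\widehat G^{\tau^*}\rtimes\Gamma$. It is simply connected and $\bQ$-simple. Its maximal torus is $T_H=T/(1-\tau^*)T$, its Weyl group is $W^{\tau^*}$, and its diagram has vertex set $\Delta/\langle\tau^*\rangle$, with the induced actions of $\Gamma$ and $\iota$. Write $\Nm:T\to T_H$ for the projection.

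The sum over a $\tau^*$-orbit of positive roots is a positive multiple of a positive root of $H$. The fundamental weights of $H$ are the orbit sums of those of $G$. So $G$ and $H$ have the same $\rho$, and the dominant weights of $H$ are the $\tau^*$-invariant dominant weights of $G$.

\begin{definition}
The triple $(G,\tau,F)$ is foldable if there are groups $H_0=G^*$, $H_1,\dots,H_r$, with $r\ge1$, such that
\begin{enumerate}
\item $H_{i+1}$ is the fold of $H_i$ by a pinned automorphism $\tau_i$, and $\tau_0$ acts on $\Delta$ as $\tau$ does;
\item $\lambda$ is invariant under each $\tau_i$ in turn, so that it is a weight of every $H_i$;
\item $\iota c$ acts trivially on the diagram of $H_r$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:fold}
Let $F$ be $\tau$-stable. The triple is foldable in each of the following cases.
\begin{enumerate}
\item $G(\bR)^\tau$ has equal rank. In this case {\rm(E)} holds too.
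\item $k$ is totally real or CM, $F$ is pure, and $H_1$ is not of type ${}^6D_4$.
\item $k$ is obtained from a totally real field by a tower of cyclic extensions, $\tau$ is $k$-linear, $F$ is trivial, and $G$ is not of type ${}^6D_4$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A Cartan subalgebra of $\fg^\tau$ contains elements regular in $\fg$ \cite[\S1.1]{KS}. Applied to a compact one, this gives (E). Such an element defines a Borel pair stable under $\tau$ and under a Cartan involution $\theta$, and $\theta$ is trivial on the $\tau$-fixed part of the Cartan subalgebra. So $\iota c$ preserves each $\tau$-orbit in $\Delta$, and we take $r=1$.

(2) The group $H_1$ is a restriction of scalars from a subfield $k'$ of $k$, again totally real or CM. We work on its diagram. Let $\Omega^0\subset\Omega$ be the subgroup preserving every component. Both groups are normalized by $\Gamma$, which is transitive on the components.

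Suppose $\Omega^0\neq1$. Then its image $A$ in the automorphism group of a component is nontrivial. Let $A'$ be the image of the stabilizer of this component in $\Gamma$. Outside type $D_4$ the automorphism group has order two. In type $D_4$ we have $\iota=1$, so $A\subset A'$, and $A'\ne S_3$ forces $A=A'$ to have prime order. In either case a generator of $A$ commutes with $A'$. It therefore extends to a $\Gamma$-equivariant automorphism of the whole diagram, with the same orbits as $\Omega^0$. This automorphism fixes $\lambda$, and we fold by it. The new components have type $A_1$, $B_n$, $C_n$, $F_4$ or $G_2$, and have no symmetries.

So we may assume $\Omega^0=1$. If $k'$ is totally real, then $\Omega=\Omega^0$ and we are done. If $k'$ is CM, all $c'$ induce the same permutation of the components, so $\Omega=\{1,\iota c\}$. Then $\iota c$ commutes with $\Gamma$ and fixes $\lambda$, and we fold by it.

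(3) If a component of the diagram of $H_1$ has a nontrivial symmetry, it has one which commutes with $\operatorname{Gal}(\overline\bQ/k)$, because this group acts through a cyclic quotient. After folding by it we have the restriction of scalars of a split $k$-group with $\iota=1$. Now fold by generators of the successive cyclic Galois groups. The result is a split group over a totally real field with $\iota=1$.
\end{proof}

\section{Twisted conjugacy classes}

\subsection{}\label{s:forms} The group $M=(G^*_{ad})^{\tau^*}$ is connected, so it is the image of $(G^*)^{\tau^*}$. If $G'$ is the twist of $G^*$ by a Galois cocycle with values in $M$, then $\tau^*$ defines a rational automorphism $\tau'$ of $G'$. We call $(G',\tau')$ a \emph{form} of $(G^*,\tau^*)$, and say that it \emph{lies over} the fold $H$. In particular every inner form of $H$, with the identity automorphism, lies over $H$. Isomorphisms between inner forms are always taken in the given inner class.

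We recall some facts from \cite[\S\S1.1, 1.3, 3.2, 3.3]{KS}. Let $\fc=T_H/W^{\tau^*}$, and let $\fc^\circ$ be the image of the regular elements. The quotient of $G'\tau'$ by conjugation is a map
\[\chi:G'\tau'\longrightarrow\fc,\qquad \chi(t\tau')=\text{the class of }\Nm(t).\]
It is defined over $\bQ$, because the cocycle acts by conjugation. For $y\in\fc^\circ$ the fiber $X_y$ is a single semisimple class. Its stabilizers are conjugate to $T^{\tau^*}$, which is connected since $\tau^*$ permutes a basis of $X_*(T)$.

If $y$ is rational over a field $E$, the stabilizers define an $E$-torus $I_y$. Let $T_y$ be the corresponding torus for $(H,1)$. Then $\Nm$ induces an $E$-isogeny $I_y\to T_y$, whose degree $e$ does not depend on $y$.

We also use the following \cite[\S7]{Bo}. There is a class $\eta_y\in H^2(E,I_y)$ which vanishes if and only if some $G'$-torsor maps equivariantly to $X_y$ over $E$. In that case $H^1(E,I_y)$ acts transitively on the isomorphism classes of torsors equipped with such a map.

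\subsection{The real case} Let $\sigma_c$ be the compact conjugation of $G^*(\bC)$ attached to the pinning, and let $\theta_0$ be the pinned automorphism inducing $\iota c$. These commute with each other and with $\tau^*$. Let $t\in T_{ad}$ satisfy $\alpha(t)=\pm1$ for the simple roots fixed by $\theta_0$, and $\alpha(t)=1$ for the other simple roots. Then $\sigma_t=\Int(t)\theta_0\sigma_c$ defines a real inner form of $G^*$, with Cartan involution $\Int(t)\theta_0$. Every real inner form, together with a Cartan involution $\theta$ and a $\theta$-stable Borel pair with real torus, arises in this way. This is the description by Vogan diagrams \cite[VI.8]{Kn}.

We call the form with $t=1$ \emph{quasi-compact}. It is compact if $\iota c=1$. In general its simple factors are compact, complex, $SL(n,\mathbb H)$, $Spin(2n-1,1)$, $E_{6(-26)}$, or $SL(2n+1,\bR)$. All but the last have only one conjugacy class of maximal tori \cite[VI.10, VI.11]{Kn}.

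\begin{lemma}\label{l:forms}
\begin{enumerate}
\item $(G^*,\tau^*)$ has a form $(G',\tau')$ with $G'(\bR)$ quasi-compact.
\item Let $(G,\tau)$ satisfy {\rm(E)}, and let $\tau^*$ act on $\Delta$ as $\tau$ does. Then there are a form $(G',\tau')$ of $(G^*,\tau^*)$ and an isomorphism $G'_\bR\cong G_\bR$ which carries $\tau'$ into $\Int(G(\bR))\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $t$ is fixed by $\tau^*$. Then $\sigma_t$ commutes with $\tau^*$, so it differs from the conjugation of $G^*$ by a cocycle in $M(\bC)$. As $M$ is connected, $H^1(\bQ,M)\to H^1(\bR,M)$ is onto \cite[Prop.~6.17]{PR}. So $(\sigma_t,\tau^*)$ comes from a form over $\bQ$. The choice $t=1$ proves (1).

For (2), let $X$ be as in (E). The automorphisms $\tau$ and $\exp(\bR\operatorname{ad}X)$ generate a relatively compact group, so they commute with a Cartan involution $\theta$. The Borel pair defined by $X$ is stable under $\tau$ and $\theta$. Use it to write the conjugation of $G$ as $\sigma_t$. Since $\tau$ commutes with $\theta$, it preserves the signs $\alpha(t)$. Hence $t$ is fixed by $\tau^*$, and we obtain $(G',\tau')$.

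The automorphisms $\tau$ and $\tau^*$ are real, preserve $(B,T)$ and agree on $\Delta$. So they differ by an element of $T_{ad}(\bR)$. Now $\sigma_t$ acts on the basis $\Delta$ of $X^*(T_{ad})$ by $-\theta_0$. Thus $T_{ad}(\bR)$ is a product of circles and copies of $\bC^\times$. It is connected, and so it is the image of $T(\bR)$.
\end{proof}

\begin{lemma}\label{l:tori}
Let $(G',\tau')$ lie over $H$, and let $H^c$ be an inner form of $H$ with $H^c(\bR)$ quasi-compact. If $x\in H^c(\bR)$ is regular and close enough to $1$, then $\chi(x)\in\chi(G'(\bR)\tau')$.
\end{lemma}

\begin{proof}
The group $L=G'^{\tau'}$ is an inner form of $(G^*)^{\tau^*}$. The isogeny $T^{\tau^*}\to T_H$ identifies the Weyl groups and chambers of $L$ and $H^c$, compatibly with $c$. A real maximal torus of either group has a \emph{type}, the Weyl conjugacy class of the involution by which complex conjugation acts on its real cocharacter space. In both groups the fundamental tori have type $-\iota c$.

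The $\bR$-simple factors of $L$ and $H^c$ correspond. In a factor of $H^c$ other than $SL(2n+1,\bR)$ all maximal tori are fundamental. A factor $SL(2n+1,\bR)$ corresponds to a factor of $L$ of inner type $A_{2n}$, which is split. So every type which occurs in $H^c$ occurs in $L$.

Let $T_x$ be the centralizer of $x$, and choose $S\subset L$ of the same type. Then $\Nm$ gives a real isogeny $n:S\to T_x$ with $\chi(s\tau')=\chi(n(s))$. Its image contains $T_x(\bR)^0$, which contains $x$ when $x$ is close to $1$.
\end{proof}

\section{Orbital integrals}

In this section $(G',\tau')$ lies over $H$, and $E$ is a completion of $\bQ$.

\subsection{} For $y\in\fc^\circ(E)$ choose Haar measures on $I_y(E)$ and $T_y(E)$ which correspond locally under the isogeny. For $f$ on $G'(E)\tau'$ put
\[O_\delta(f)=\int_{I_y(E)\backslash G'(E)}f(g^{-1}\delta g)\,dg,\qquad SO_y(f)=\sum_{\delta\in X_y(E)/G'(E)}O_\delta(f).\]
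We say that $f$ \emph{matches} a function $\varphi$ on $H(E)$ if $SO_y(f)=SO_y(\varphi)$ for all $y\in\fc^\circ(E)$.

This is the transfer of \cite{KS} for the endoscopic datum with $s=1$ and the natural inclusion ${}^LH\subset{}^LG$, because the transfer factor of that datum is constant. Indeed, $\Delta_I$ and $\Delta_{III}$ are pairings with classes built from $s$ and from the discrepancy between the embeddings of ${}^LT_y$ in ${}^LH$ and in $\widehat G^{\tau^*}\rtimes\Gamma$. Here these two groups coincide and the classes are trivial. The terms $\Delta_{II}$ and $\Delta_{IV}$ are quotients of a product over the restricted roots by a product over the roots of $H$, and the two products agree \cite[\S\S4.2--4.5]{KS}. In type $A_{2n}$ this last point is the identity $(z-1)(z+1)=z^2-1$.

In particular the Weyl discriminants agree. By the Weyl integration formula there is a constant $C>0$ such that, for matching functions and a function $d$ on $\fc^\circ(E)$,
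\begin{equation}\label{e:weyl}
\int f\cdot(d\circ\chi)=C\int\varphi\cdot(d\circ\chi)
\end{equation}
whenever the integrals converge absolutely.

\begin{proposition}[Ng\^o, Waldspurger \cite{Ng,Wa}]\label{p:fl}
For almost all $p$, the characteristic functions of $G'(\bZ_p)\tau'$ and $H(\bZ_p)$ match, when both groups are given volume one.
\end{proposition}

No constant intervenes. For $y$ with regular reduction the two sides are $\vol I_y(\bZ_p)^{-1}$ and $\vol T_y(\bZ_p)^{-1}$, and these are equal when $p\nmid e$.

\subsection{The real case} A \emph{multiplier} is a compactly supported $W$-invariant distribution $\alpha$ on $X_*(T)\otimes\bR$. Let $\hat\alpha$ be its Laplace transform, a function on $\ft^*$. By \cite{Ar1}, for each test function $f$ there is a test function $f_\alpha$ with $\tilde\pi(f_\alpha)=\hat\alpha(\nu)\tilde\pi(f)$ whenever $\pi$ has infinitesimal character $\nu$. We let $\alpha$ act on functions on $H(\bR)$ through the restriction of $\hat\alpha$ to $\ft_H^*=(\ft^*)^{\tau^*}$.

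\begin{proposition}[Shelstad, Waldspurger]\label{p:real}\
\begin{enumerate}
\item Every test function on $G'(\bR)\tau'$ matches one on $H(\bR)$.
\item If $f$ matches $\varphi$, then $f_\alpha$ matches $\varphi_\alpha$.
\item A finite linear combination of characters of $H(\bR)$ which vanishes on all test functions matching $0$ is stable. That is, it has the form $d\circ\chi$ on the regular set.
\end{enumerate}
\end{proposition}

Part (1) is \cite{Sh}, in the $K$-finite form \cite[IV.3.4]{MW}. For (3) see \cite[IV.2]{MW}. Part (2) holds because stable tempered characters determine stable orbital integrals \cite[IV.2]{MW}, and transfer to combinations of twisted characters with the corresponding infinitesimal character \cite[IV.3]{MW}.

\subsection{Split primes}\label{s:elem} Let $u$ be a prime such that $G^*$ is split over $\bQ_u$ and the cocycle defining $G'$ is trivial over $\bQ_u$. Write $\pi_U$ for the Jacquet module along the Borel subgroup. Call $a\in T_H(\bQ_u)$ \emph{contracting} if $|\alpha(a)|<1$ for all positive roots. Fix a compact open subgroup $T_1\subset T_H(\bQ_u)$.

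\begin{lemma}\label{l:elem}
For contracting $a$ there are matching functions $f_a$ and $\varphi_a$, supported over $\fc^\circ$, with the following properties.
\begin{enumerate}
\item $\tr\sigma(\varphi_a)=\tr(a\mid\sigma_U^{T_1})$ for all irreducible $\sigma$.
\item $\int f_a$ is independent of $a$.
\item If $\tr\tilde\pi(f_a)\neq0$, then $\pi_U\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conjugation map $H(\bZ_u)\times aT_1\to H(\bQ_u)$ is submersive. Let $\varphi_a$ be the density of the image of the invariant probability measure. At a contracting element the character of $\sigma$ equals that of $\sigma_U$ \cite{Ca}. This gives (1).

The map $\Nm$ is onto on $\bQ_u$-points, since its kernel is a split torus. So $y\mapsto SO_y(\varphi_a)$ is a locally constant function, with compact support in the image of the open set of conjugates of the elements $t\tau'$ with $\Nm(t)\in aT_1$. As $\chi$ is submersive there, some $f_a$ supported in this set matches $\varphi_a$. Then (2) follows from \eqref{e:weyl}. The elements $t\tau'$ contract $U$, so (3) follows from the twisted form of Casselman's theorem \cite[\S7]{Ro}.
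\end{proof}

\section{Lefschetz functions}

\subsection{}\label{s:lef} Let $G$ be any simply connected semisimple group over $\bQ_p$, with an automorphism $\tau$ of finite order. Let $\fL$ be the Lefschetz function on $G(\bQ_p)\tau$ built from the facets of a chamber; see \cite[\S2]{Ko}, \cite[\S8]{BLS} and \cite[\S VIII]{BS}. It has the following properties.
\begin{itemize}
\item[(L1)] If $\delta$ is regular semisimple with centralizer $I$, then $O_\delta(\fL)$ equals $\vol I(\bQ_p)^{-1}$ if $I$ is anisotropic, and $0$ otherwise.
\item[(L2)] $\tr\tilde\pi(\fL)$ is the Lefschetz number of $\tau$ on $H^*(G(\bQ_p),\pi)$. If $\pi$ is irreducible and unitary, this cohomology vanishes unless $\pi$ is trivial or Steinberg on each simple factor \cite[XI.3]{BW}. For the trivial representation the trace is $1$. For $\tau=1$ and the Steinberg representation it is $\pm1$.
\item[(L3)] If $\tau=1$, then $\fL$ is supported in a union of compact subgroups, and $\fL(1)\neq0$.
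\end{itemize}

Now let $G$ be reductive, and let $j:G_{sc}\to G$ be the simply connected cover of the derived group. Choose a $\tau$-stable torsion free compact open subgroup $Z_1$ of the center of $G(\bQ_p)$. Define $\fL$ as the direct image of $\fL^{sc}\otimes1_{Z_1}$. It is supported on $j(G_{sc}(\bQ_p))Z_1\tau$, a coset of an open normal subgroup. Its regular orbital integrals are sums, with positive coefficients, of orbital integrals of $\fL^{sc}$. So they are nonnegative, they vanish off the elliptic set, and they are positive at the image of an elliptic regular element of $G_{sc}(\bQ_p)\tau$. Its trace on $\tilde\pi$ is a positive multiple of the Lefschetz number on $H^*(G_{sc}(\bQ_p),\pi^{Z_1})$.

\subsection{} We return to a form $(G',\tau')$ over $H$.

\begin{lemma}\label{l:ep}
For every $p$, the Lefschetz function of $(G',\tau')$ matches a positive multiple of that of $(H,1)$.
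\end{lemma}

\begin{proof}
If $I_y$ is isotropic, both stable orbital integrals vanish. Otherwise $H^2(\bQ_p,I_y)=0$. Since also $H^1(\bQ_p,G')=1$, the class $X_y$ has a rational point by \ref{s:forms}, and its rational orbits are indexed by $H^1(\bQ_p,I_y)$. By (L1),
\[SO_y(\fL)=|H^1(\bQ_p,I_y)|/\vol I_y(\bQ_p).\]
The same formula holds for $H$ with $T_y$. Let $A$ be the kernel of $I_y\to T_y$. By the long exact sequence, the quotient of the two expressions is
\[|H^1(\bQ_p,A)|\,|H^0(\bQ_p,A)|^{-1}|H^2(\bQ_p,A)|^{-1}.\]
By Tate's Euler characteristic formula this is $|e|_p^{-1}$, which does not depend on $y$.
\end{proof}

\section{The twisted trace formula}

\subsection{The simple form}\label{s:simple} In this subsection $G$ is reductive, and $\tau$ has no fixed vector in the Lie algebra of the split center $A_G$. Let $f=\otimes f_v$ be a test function on $G(\bA)\tau$ which is a Lefschetz function at two primes. Let $R(f)$ be its trace on the discrete spectrum of $G(\bQ)A_G(\bR)^0\backslash G(\bA)$. This is a sum of terms $\tilde m(\pi)\tr\tilde\pi(f)$ over the $\tau$-stable discrete $\pi$. For $\tau=1$ the coefficient is the multiplicity $m(\pi)$.

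\begin{lemma}\label{l:cusp}
Let $\pi$ be discrete, and suppose that no $\bQ$-simple factor of $G_{sc}$ acts trivially. Then no noncompact simple factor of any $G_{sc}(\bQ_p)$ acts trivially. If moreover $\tr\tilde\pi_p(\fL)\ne0$, then $\pi_p$ restricts to a multiple of the Steinberg representation of $G_{sc}(\bQ_p)$, and $\pi$ is cuspidal.
\end{lemma}

\begin{proof}
The first claim is strong approximation, and the second then follows from (L2). In particular $\pi_p$ is tempered. A discrete representation with a tempered component is cuspidal \cite{Wal}, \cite[\S4]{Cl2}.
\end{proof}

\begin{proposition}\label{p:simple}
Suppose that every $\delta\in G(\bQ)\tau$ which is $G(\bA)$-conjugate into the support of $f$ is regular semisimple. Then
\begin{equation}\label{e:simple}
R(f)=\sum_\delta a(\delta)O_\delta(f),
\end{equation}
where the sum is over the elliptic regular classes in $G(\bQ)\tau$, and $a(\delta)>0$. If $G$ is simply connected and semisimple, $a(\delta)=\vol(I(\bQ)\backslash I(\bA))$, with $I$ the centralizer of $\delta$.
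\end{proposition}

\begin{proof}
The function $f$ is cuspidal at two places, so Arthur's simple trace formula applies; see \cite[Thm.~7.1]{Ar2}, completed in the twisted case by \cite{KR,DM}, and \cite[\S9]{BLS}. Its geometric side is a sum of invariant orbital integrals, of which only the elliptic regular ones survive.

Its spectral side is a positive multiple of $R(f)$, the multiple being $1$ for semisimple $G$, plus twisted characters of summands of representations unitarily induced from proper parabolic subgroups. Such a summand has no $G_{sc}(\bQ_p)$-cohomology. Indeed, Shapiro's lemma reduces this to the cohomology of a Levi subgroup in a unitary module twisted by $\delta_P^{1/2}$, and the center acts on that module by nonunitary characters. So the extra terms vanish by (L2).
\end{proof}

In all our applications only cuspidal representations and the trivial representation contribute to $R(f)$, so the sum converges absolutely.

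\subsection{The geometric side} Let $(G',\tau')$ lie over $H$. For $y\in\fc^\circ(\bQ)$ choose the local measures on $T_y$ with product the Tamagawa measure. Those on the isogenous torus $I_y$ then have the same property.

\begin{proposition}\label{p:stab}
Let $f$ be a Lefschetz function at two primes, and be supported over $\fc^\circ$ at some place. Then
\[R(f)=\sum_{y\in\fc^\circ(\bQ)}\ \prod_v SO_y(f_v).\]
\end{proposition}

\begin{proof}
Let $f_p=\fL$. Fix $y$ and put $I=I_y$. We compare the terms over $y$ in \eqref{e:simple} with the product. Both vanish unless $I$ is anisotropic over $\bQ_p$ and $X_y$ has points everywhere locally, so assume this.

The class $\eta_y$ is locally trivial. It is then trivial, because $I$ is anisotropic at one place \cite[Prop.~6.12]{PR}. Thus a $G'$-torsor maps to $X_y$. Since $H^1(\bQ,I)\to H^1(\bR,I)$ is onto, we can take the torsor to be trivial over $\bR$. It is then trivial by the Hasse principle, and $X_y$ has a rational point.

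With this base point, the orbits in $X_y(\bQ_v)$ are indexed by $H^1(\bQ_v,I)$ for finite $v$, and by a subset $D\subset H^1(\bR,I)$ for $v=\infty$. By the Hasse principle again, the rational orbits are indexed by the classes in $H^1(\bQ,I)$ whose real component lies in $D$. Tate--Nakayama duality gives an exact sequence
\[0\to\ker^1(\bQ,I)\to H^1(\bQ,I)\to\bigoplus_vH^1(\bQ_v,I)\to X_*(I)_\Gamma .\]
The summand $H^1(\bQ_p,I)=X_*(I)_{\Gamma_p}$ already maps onto the last group. Hence $H^1(\bQ,I)\to\bigoplus_{v\ne p}H^1(\bQ_v,I)$ is onto, and its fibers have cardinality
\[\frac{|\ker^1(\bQ,I)|\,|H^1(\bQ_p,I)|}{|X_*(I)_\Gamma|}=\frac{|H^1(\bQ_p,I)|}{\vol(I(\bQ)\backslash I(\bA))}\]
by Ono's formula for the Tamagawa number. By (L1), $O_\delta(f_p)$ is the same for all the $|H^1(\bQ_p,I)|$ local orbits. Summing over the fibers gives the product.
\end{proof}

\subsection{The harmonic side} Let $R_\nu(f)$ be the part of $R(f)$ with infinitesimal character $\nu$. It is a finite sum. Since $f$ has a fixed level and finitely many $K$-types, the $\nu$ which occur have bounded real parts, and only finitely many lie in any bounded set. Also $R(f_\alpha)=\sum_\nu\hat\alpha(\nu)R_\nu(f)$.

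\begin{lemma}\label{l:sep}
Let $(b_\nu)$ be a summable family indexed by a subset of $\ft^*/W$ with these two properties. If $\sum b_\nu\hat\alpha(\nu)=0$ for all multipliers, then every $b_\nu$ is zero.
\end{lemma}

\begin{proof}
We have $\sum_\nu b_\nu\sum_we^{\langle w\nu,x\rangle}=0$ for all real $x$. Integrating against derivatives of Gaussians gives $\sum b_\nu P(\nu)e^{s(\nu,\nu)}=0$ for every $s>0$ and every invariant polynomial $P$. Fix $\mu$. Only finitely many other $\nu$ satisfy $\operatorname{Re}(\nu,\nu)\ge\operatorname{Re}(\mu,\mu)$. Choose $P$ vanishing at these, with $P(\mu)=1$. Divide by $e^{s(\mu,\mu)}$ and let $s\to\infty$. Dominated convergence gives $b_\mu=0$.
\end{proof}

\section{A comparison of trace formulas}

\subsection{}\label{s:adapt} We work with a finite collection of forms, and with a weight $\lambda$ which is a dominant weight of all the groups and folds involved. Put $\mu=\lambda+\rho$. Let $V$ be a finite set of at least two primes, outside which the groups and automorphisms have reductive models and proposition \ref{p:fl} holds. Let $u\notin V$ satisfy the conditions of \ref{s:elem} for all the forms.

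\begin{definition}
A discrete automorphic representation $\pi$ is adapted if it is nontrivial, has infinitesimal character $\mu$, is Steinberg at the primes of $V$, is spherical at the primes outside $V\cup\{u\}$, and satisfies $(\pi_u)_U\neq0$.
\end{definition}

Adapted representations are cuspidal by lemma \ref{l:cusp}.

\begin{proposition}\label{p:base}
If $H^c(\bR)$ is compact and $u$ is large enough in terms of $V$, then $H^c$ has an adapted representation.
\end{proposition}

\begin{proof}
Let $J$ be the pro-$u$ radical of an Iwahori subgroup of $H^c(\bZ_u)$. Give $H^c(\bR)$ volume one, and let $f_\infty$ be the conjugate of the character of highest weight $\lambda$. Take $f_p=\fL$ for $p\in V$, $f_u=1_J/\vol J$, and the unit elsewhere.

A rational $\gamma$ which is conjugate into the support lies in a compact subgroup of $H^c(\bA)$, by (L3). So it has finite order, and the order is a power of $u$. If $u-1$ exceeds the dimension of a faithful rational representation, then $\gamma=1$. The trace formula for the compact quotient therefore reads
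\[R(f)=\vol(H^c(\bQ)\backslash H^c(\bA))f(1)=C\,[H^c(\bZ_u):J],\]
where $C\ne0$ is independent of $u$. The trivial representation contributes $0$ or $1$. So for large $u$ a nontrivial $\sigma$ contributes. It is Steinberg on $V$ by lemma \ref{l:cusp}. Finally $\sigma_u^J\neq0$ implies $(\sigma_u)_U\ne0$ \cite[Prop.~6.7]{MP}.
\end{proof}

\subsection{} The next result undoes one fold.

\begin{proposition}\label{p:lift}
Let $(G',\tau')$ lie over $H$, and let $H^c$ be an inner form of $H$ with $H^c(\bR)$ quasi-compact. If $H^c$ has an adapted representation, then $G'$ has a $\tau'$-stable adapted representation.
\end{proposition}

\begin{proof}
Choose $T_1$ so that $(\sigma_u)_U^{T_1}\ne0$ for some adapted $\sigma$, and fix a contracting $a$. For $n\ge1$ let $f^{(n)}$ be the function on $G'(\bA_f)\tau'$ which is $\fL$ at the primes of $V$, is $f_{a^n}-f_{a^{n+1}}$ at $u$, and is the unit elsewhere. Define $\varphi^{(n)}$ on $H(\bA_f)$ and $\varphi_c^{(n)}$ on $H^c(\bA_f)$ in the same way, with $\varphi_{a^n}-\varphi_{a^{n+1}}$ at $u$. By lemma \ref{l:elem} all three have trace zero on the trivial representation.

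\emph{Step 1: a character identity.} Let $f_\infty$ match $\varphi_\infty$. By propositions \ref{p:fl} and \ref{p:stab} and lemmas \ref{l:elem} and \ref{l:ep},
\[R^{G'}(f_\infty f^{(n)})=C\,R^H(\varphi_\infty\varphi^{(n)}),\]
where $C>0$ does not depend on the pair. This persists when a multiplier is applied to both functions. Since $\mu$ is regular and $\tau^*$-fixed, $W\mu\cap\ft_H^*=W^{\tau^*}\mu$. So lemma \ref{l:sep} gives
\[R^{G'}_\mu(f_\infty f^{(n)})=C\,R_\mu^H(\varphi_\infty\varphi^{(n)}).\]

Taking $f_\infty=0$, we see from proposition \ref{p:real}(3) that $R^H_\mu(\,\cdot\,\varphi^{(n)})$ is stable. Let it be given by $d_n\circ\chi$. The distribution $R_\mu^{G'}(\,\cdot\,f^{(n)})$ is a finite combination of twisted characters. By proposition \ref{p:real}(1) and \eqref{e:weyl}, it is given on the regular set by a positive multiple of $d_n\circ\chi$. The same argument applies to the form $(H^c,1)$ and $\varphi^{(n)}_c$, with the same function $d_n$.

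\emph{Step 2: nonvanishing.} For $n\geq0$ and regular $x\in H^c(\bR)$ put
\[A_n(x)=\sum_{\sigma\text{ adapted}}m(\sigma)\,\Theta_{\sigma_\infty}(x)\,\tr\big(a^n\mid(\sigma_u)_U^{T_1}\big).\]
The sum is finite, because by Jacquet's lemma the $\sigma$ which occur have bounded level. By lemma \ref{l:cusp} and step 1, $d_n(\chi(x))$ is a nonzero multiple of $A_n(x)-A_{n+1}(x)$ for $n\ge1$.

The function $A_0$ is the character of a nonzero unitary representation of finite length. It is positive on $h*h^*$ for suitable smooth $h$ with arbitrarily small support. Hence $A_0(x)\neq0$ for some regular $x$ to which lemma \ref{l:tori} applies.

Each $\sigma_u$ is nontrivial on every simple factor, so its matrix coefficients vanish at infinity \cite{HM}. Their asymptotics along $a^n$ are given by the Jacquet module. So the eigenvalues $z$ of $a$ on $(\sigma_u)_U$ satisfy $0<|z|<1$. Write $A_n(x)=\sum_zb_zz^n$ with distinct $z$. The $b_z$ are not all zero. Therefore
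\[A_n(x)-A_{n+1}(x)=\sum_zb_z(1-z)z^n\]
is nonzero for some $n\ge1$. Fix such an $n$.

\emph{Step 3: conclusion.} By lemma \ref{l:tori}, $\chi(x)=\chi(\delta)$ for some $\delta\in G'(\bR)\tau'$. By step 1 the character $R^{G'}_\mu(\,\cdot\,f^{(n)})$ does not vanish at $\delta$. So there is a $\tau'$-stable discrete $\pi$ of infinitesimal character $\mu$ with $\tr\tilde\pi_f(f^{(n)})\neq0$. It is nontrivial, and it is spherical outside $V\cup\{u\}$. It is Steinberg on $V$ by lemma \ref{l:cusp}, and $(\pi_u)_U\ne0$ by lemma \ref{l:elem}(3).
\end{proof}

\subsection{} We also need to change the inner form at finite places. The argument is a variant of \cite[\S5]{Ko}; compare \cite[\S6]{KrS}.

\begin{proposition}\label{p:inner}
Let $G$ and $G'$ be inner forms of $G^*$, identified at all places outside a finite set $V_0$ of at least two primes. Let $w\notin V_0$ be a prime at which they split, and put $V=V_0\cup\{w\}$. Let $\pi'$ be a cuspidal representation of $G'$ which is Steinberg on $V$. Then $G$ has a cuspidal representation $\pi$ which is Steinberg on $V$ and satisfies $\pi_v\cong\pi'_v$ for all $v\notin V$, including $v=\infty$.
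\end{proposition}

\begin{proof}
Both $(G,1)$ and $(G',1)$ lie over $G^*$. On both groups take Lefschetz functions on $V_0$, the function $\varphi_a$ with $T_1=T(\bZ_w)$ at $w$, and the same arbitrary function away from $V$. By proposition \ref{p:stab} and lemma \ref{l:ep} the two traces agree up to a positive constant. By lemma \ref{l:sep} so do their parts with the infinitesimal character of $\pi'$. At a given level these are finite sums, so we may use linear independence of characters away from $V$.

A representation which agrees with $\pi'$ away from $V$ is nontrivial. So it is Steinberg on $V_0$ if it contributes. We obtain, with $C\ne0$ independent of $a$,
\[\sum_\pi m(\pi)\tr\big(a\mid(\pi_w)_U^{T_1}\big)=C\sum_{\pi''}m(\pi'')\tr\big(a\mid(\pi''_w)_U^{T_1}\big).\]
Here $\pi$ and $\pi''$ run over the discrete representations of $G$ and $G'$ which agree with $\pi'$ away from $V$ and are Steinberg on $V_0$.

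Distinct characters of $T(\bQ_w)$ are linearly independent on the semigroup of contracting elements. The Jacquet module of $\pi'_w$ is the modulus $\delta_B$, so $\delta_B$ occurs on the right. Hence it occurs in some $(\pi_w)_U$. By Frobenius reciprocity $\pi_w$ embeds in the unnormalized induction of $\delta_B$, whose only irreducible submodule is the Steinberg representation. Finally $\pi$ is cuspidal by lemma \ref{l:cusp}.
\end{proof}

\section{The main theorems}

\subsection{} Let $G=\Res_{k/\bQ}G_0$ be as in section II, with $k$ any number field.

\begin{theorem}\label{t:main}
Suppose that $(G,\tau,F)$ is foldable and that {\rm(E)} holds. For every finite set $S$ of primes there are infinitely many $\tau$-stable cuspidal representations $\pi$ of $G(\bA)$ which are Steinberg on $S$ and satisfy $H^*(\fg,K;\pi_\infty\otimes F^*)\ne0$.
\end{theorem}

\begin{proof}
Let $H_i$ and $\tau_i$ be as in the definition, and put $\tau_r=1$. For $1\le i\le r$ choose a form $(H_i^c,\tau_i^c)$ of $(H_i,\tau_i)$ as in lemma \ref{l:forms}(1). The group $H_r^c(\bR)$ is compact. Choose a form $(G',\tau')$ of $(G^*,\tau_0)$ as in lemma \ref{l:forms}(2).

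Let $E$ be a number field over which all these groups split and all the cocycles become trivial. Enlarge it so that there is an isomorphism $\psi:G'_E\to G_E$ carrying $\tau'$ into $\Int(G(E))\tau$. Let $V_0\supset S$ be large enough for \ref{s:adapt}, and such that $(G,\tau)$ also has a reductive model outside $V_0$. Choose $w\notin V_0$ split completely in $E$, and put $V=V_0\cup\{w\}$. Then choose a large prime $u\notin V$ split completely in $E$.

By proposition \ref{p:base}, $H_r^c$ has an adapted representation. Proposition \ref{p:lift} gives one successively on $H^c_{r-1},\dots,H_1^c$, and finally a $\tau'$-stable adapted representation $\pi'$ of $G'$.

We identify $G'$ with $G$ outside $V_0$ as follows. At infinity we use lemma \ref{l:forms}(2), and at $u$ and $w$ we use $\psi$. At the other primes we use an isomorphism of the models over $\bZ_p$, which exists by Lang's theorem. Let $\pi$ be given by proposition \ref{p:inner}. We check that each $\pi_v$ is $\tau$-stable.
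\begin{itemize}
\item For $v\in V$ it is the Steinberg representation.
\item For $v=\infty$ and $v=u$ it is $\tau'$-stable, and $\tau'$ differs from $\tau$ by conjugation by an element of $G(\bQ_v)$.
\item At any other prime $p$ it is spherical and $\tau'$-stable, and $\tau'$ differs from $\tau$ by an element of $G_{ad}(\bZ_p)$. That group is generated by $T_{ad}(\bZ_p)$ and the image of $G(\bZ_p)$. By the Cartan decomposition it acts trivially on the spherical Hecke algebra, so it fixes the class of $\pi_p$.
\end{itemize}

The representation $\pi_\infty$ is unitary and has the infinitesimal character of $F$. By Salamanca-Riba's theorem \cite{SR} it is a module $A_{\mathfrak q}(\lambda)$, and so $H^*(\fg,K;\pi_\infty\otimes F^*)\neq0$ \cite{VZ}. Since $\pi_w$ is not spherical and $w$ can be arbitrarily large, we obtain infinitely many $\pi$.
\end{proof}

\begin{theorem}\label{t:cm}
Let $k$ be totally real or CM, and assume that the fold of $G^*$ by $\tau$ is not of type ${}^6D_4$. If $F$ is $\tau$-stable and pure and {\rm(E)} holds, the conclusion of theorem \ref{t:main} holds.

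Conversely, suppose that $\lambda$ is regular and that some $\tau$-stable cuspidal $\pi$ has $H^*(\fg,K;\pi_\infty\otimes F^*)\ne0$. Then $F$ is $\tau$-stable and pure, and {\rm(E)} holds.
\end{theorem}

\begin{proof}
The first part is theorem \ref{t:main} with proposition \ref{p:fold}(2).

For the converse, $F$ is $\tau$-stable because its infinitesimal character is. Since $\lambda$ is regular, the unitary modules with cohomology are the tempered modules $A_{\mathfrak b}(\lambda)$. They are indexed by the $K$-orbits of $\theta$-stable Borel subalgebras \cite{VZ}. So $\tau$ preserves such an orbit. The orbit is a flag variety of $K$, on which $\tau$ has a fixed point $\mathfrak b$ by the holomorphic Lefschetz formula. The sum of the positive coroots for $(\mathfrak b,\mathfrak b\cap\bar{\mathfrak b})$, multiplied by $\sqrt{-1}$, is an element as in (E).

Temperedness and \cite{Wal} also show that all square integrable cohomology with these coefficients is cuspidal. So cuspidal cohomology equals the image of cohomology with compact support. The nonvanishing of this image is preserved by Galois conjugation of the coefficients. Thus every conjugate of $F^*$ has cohomology with some unitary module, and is therefore $\theta$-stable \cite[II.6.12]{BW}.
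\end{proof}

Put $S(K_f)=G(\bQ)\backslash G(\bA)/KK_f$.

\begin{corollary}\label{c:coh}
Let $k$ be obtained from a totally real field by a tower of cyclic extensions, and assume that $G_0$ is not of type ${}^6D_4$. Then $H^*_{cusp}(S(K_f),\bC)\ne0$ for $K_f$ small enough. More precisely, infinitely many cuspidal representations contribute as $K_f$ shrinks.
\end{corollary}

\begin{proof}
Apply theorem \ref{t:main} and proposition \ref{p:fold}(3) with $\tau=1$. Condition (E) holds because a Cartan subalgebra of $\mathfrak k$ contains elements regular in $\fg$.
\end{proof}

\subsection{An example} Let $G$ be of inner type $E_6$ over $\bQ$ with nontrivial Tits algebra, for instance a form of $\bQ$-rank two built from a cubic division algebra. An outer automorphism would send the Tits algebra to its opposite, so $G$ has none. As $\iota c\ne1$, no rational automorphism is of Cartan type or has an equal rank centralizer. So the theorems of \cite{BLS} and \cite{BS} do not apply. Here the chain of folds is $E_6$, $E_6$, $F_4$, and theorem \ref{t:cm} gives cuspidal cohomology for every self-dual $F$. No other $F$ can have any, by \cite[II.6.12]{BW}.

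\subsection{Reductive groups} In the equal rank case no comparison is needed. Instead of isolating the class of $\tau$, as in \cite{BS}, we isolate a regular class on which the character of $F$ does not vanish.

\begin{theorem}\label{t:red}
Let $G$ be connected reductive over $\bQ$, and let $\tau$ be a $\bQ$-automorphism of finite order such that $G(\bR)^\tau$ has a compact Cartan subgroup. For every $\tau$-stable irreducible algebraic $F$ there is a $\tau$-stable cuspidal $\pi$ with $H^*(\fg,K;\pi_\infty\otimes F^*)\neq0$.
\end{theorem}

\begin{proof}
The hypothesis implies that of \ref{s:simple}. Extend $F$ to $G\rtimes\langle\tau\rangle$. Let $f_\infty$ be the real Lefschetz function, whose trace on $\tilde\pi_\infty$ is the Lefschetz number of $\tau$ on $H^*(\fg,K;\pi_\infty\otimes F^*)$. Its orbital integral at a regular $\gamma$ vanishes unless $\gamma$ is elliptic. In that case it is $\tr F^*(\gamma)$, up to a positive factor and a nonzero constant independent of $\gamma$; see \cite{La2} and \cite[\S VII]{BS}. Choose three primes $p_1,p_2,u$, and put $f_{p_i}=\fL$.

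The elliptic regular elements form an open subset of $G_{sc}(\bQ_v)\tau$. It is nonempty for $v=\infty$ by hypothesis, and for $v=p_i$ by (L1), since $\int\fL^{sc}=1$. As $F$ is irreducible under $G_{sc}$, the polynomial $\tr F^*$ is not identically zero on $G_{sc}\tau$. By weak approximation there is $\delta\in j(G_{sc}(\bQ))\tau$ which is elliptic regular at $\infty,p_1,p_2$ and has $\tr F^*(\delta)\ne0$. At the primes other than $p_1,p_2,u$ choose $f_p\geq0$ with $f_p(\delta)>0$, almost always the unit.

Let $\chi$ be the map from $G\tau$ to its affine quotient by conjugation, and fix a compact open subgroup $K_u\subset G(\bQ_u)$. The image under $\chi$ of $\operatorname{supp}(f^u)\times\delta K_u$ is compact, so it contains only a finite set $Y$ of rational points. Let $G_1,\dots,G_m$ be the $\bQ$-simple factors of $G_{sc}$. The map $\chi$ is not constant on any $\delta j(G_i)$. So we can choose $g_i\in j(G_i(\bQ_u))\cap K_u$ such that
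\[\chi(\delta g_P)\notin Y,\qquad g_P=\prod_{i\in P}g_i,\]
for every nonempty $P\subset\{1,\dots,m\}$. Take an open subgroup $J\subset K_u$ so small that $\chi(\delta J)\cap Y=\{\chi(\delta)\}$, and $\chi(\delta Jg_P)\cap Y$ is empty for nonempty $P$. Put
\[f_u=\sum_{P\subset\{1,\dots,m\}}(-1)^{|P|}1_{\delta Jg_P}.\]

A rational element which is conjugate into the support of $f$ lies over $\chi(\delta)$. So it is geometrically conjugate to $\delta$, and at $u$ it meets only the term $1_{\delta J}$. Thus proposition \ref{p:simple} applies. Up to a common nonzero constant, each term of \eqref{e:simple} is a nonnegative multiple of $\tr F^*(\delta)$, and the term of $\delta$ is not zero. Hence $R(f)\neq0$, and some $\tau$-stable discrete $\pi$ has $\tr\tilde\pi(f)\ne0$.

Since $\tilde\pi_u(f_u)=\tilde\pi_u(1_{\delta J})\prod_i(1-\pi_u(g_i))$, no $G_i$ acts trivially. So $\pi$ is cuspidal by lemma \ref{l:cusp}. Its Lefschetz number at infinity is nonzero, and hence so is its cohomology.
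\end{proof}

\subsection{Remarks}\label{s:rem} For $GL(n)$ more precise results are available. Chenevier and Clozel \cite{CC} construct self-dual cohomological representations of $GL(2n)$ with prescribed local behavior, and Takanashi and Wakatsuki \cite{TW} obtain asymptotics for twisted traces. Darshan and Raghuram \cite{DR} treat the cuspidal cohomology of $GL(n)$ over fields which are Galois over their maximal totally real subfield, a class of fields not contained in ours. The comparison between $G_2$ and split $D_4$ twisted by triality is studied in \cite{Ta}.

Three questions remain open here. When $\lambda$ is singular we do not show that $\pi_\infty$ can be taken tempered. Groups of type ${}^6D_4$ are covered by theorem \ref{t:main} only when they happen to be foldable, because no nontrivial symmetry of a component commutes with the Galois group. Finally, folding gives nothing over a field which is not totally real and has no automorphisms.

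\end{document}
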